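\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bQ}{\overline{\mathbb Q}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\qf}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\NM}{NM}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\LS}{LS}
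\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Rational forms of spin groups as motivic Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be an indefinite quadratic form over $\Q$. By Hodge theory, the $\Q$-group $\Spin(q)$ can be the connected motivic Galois group of a motive with rational coefficients only if one entry of the signature of $q$ is divisible by $4$, and $\SO(q)$ only if one entry is even. We prove that these conditions are sufficient once the dimension of $q$ is large compared with the primes at which $q$ ramifies. For a given finite set of ramified primes, this answers Serre's question for these groups with finitely many exceptions. In a range of signatures we show that there are no exceptions. In particular, for odd $m\ge7$, a $\Q$-form of $\Spin_m$ that splits over $\R$ is a connected motivic Galois group if and only if $m\equiv\pm1 \bmod 8$.
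\end{abstract}

\maketitle

\section{Introduction}

The motivic Galois group of a pure motive with rational coefficients is a reductive group over $\Q$, and Serre asked which groups arise in this way \cite[\S 8]{Se94}. Hodge theory imposes necessary conditions, which involve only the real points of the group; see \cite{GGK} and \cite{Pa1}. The problem is to produce the motives.

Much of the work on this problem allows coefficients in a number field and prescribes the group only over $\bQ$. In that sense Tang realized $\Spin_m$ for $m\equiv0,1,7\bmod 8$ \cite{Ta}, and $E_6$ was realized in \cite{BCE} and \cite{KLM}. Less is known when the $\Q$-form is prescribed. Abelian varieties account for many groups of Hermitian type, among them $\SO(q)$ for $q$ of signature $(2,b)$. Outside the Hermitian case there are the exceptional groups of Dettweiler--Reiter \cite{DR} and Yun \cite{Yun}, the lifts constructed by Patrikis \cite{Pa2}, and the groups of particular families, such as hypersurfaces and hypergeometric families (\cite{BH}, \cite{FMS}). In these examples the family dictates the $\Q$-form. In this paper we begin with a given $\Q$-form of an orthogonal or spin group and construct a motive for it.

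For a pure motive $M$ over $\bQ$ with rational coefficients, in the sense of Andr\'e \cite{An96}, let $G_M^\circ$ be the identity component of its motivic Galois group. (The Hodge conjecture predicts that $G_M$ is connected.) We call a $\Q$-group $G$ \emph{motivic} if $G\cong G_M^\circ$ for some $M$. We call $G$ \emph{strongly motivic} if, for every finite set $\Lambda$ of primes, one can choose such an $M$, and a model of it over a number field, whose $l$-adic Galois image is a Zariski-dense subgroup of $G(\Q_l)$ for all $l\in\Lambda$. These Galois representations are direct summands of the Tate-twisted cohomology of a smooth projective variety.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $P\ge2$, and let $q$ be an indefinite quadratic form over $\Q$ of signature $(m_+,m_-)$ which is unramified at all primes greater than $P$. Assume that $m_++m_-\ge CP^3$. Then:
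\begin{enumerate}
\item $\Spin(q)$ is motivic if and only if $m_+$ or $m_-$ is divisible by $4$;
\item $\SO(q)$ is motivic if and only if $m_+$ or $m_-$ is even.
\end{enumerate}
In both cases, the group is strongly motivic if it is motivic.
\end{thm}

There are only finitely many forms of a given dimension that are unramified outside a given finite set of primes. So for each such set, Theorem \ref{main} decides Serre's question for all but finitely many indefinite forms. The two entries of the signature may be of any relative size; for example, signatures $(n,1)$ and $(4,n)$ are allowed. For a range of signatures we can remove the condition on ramification.

\begin{thm}\label{all forms}
Let $q$ be any quadratic form over $\Q$ of signature $(2a,b)$, where $a\ge2$ and $b\le10a$. Assume that $b\ge3a-2$, or that $b$ is odd and $b\ge2a-1$. Then $\SO(q)$ is strongly motivic. If $a$ is even, so is $\Spin(q)$.
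\end{thm}

\begin{cor}\label{split}
Let $m\ge7$ be odd, and let $G$ be a $\Q$-form of $\Spin_m$ that splits over $\R$. Then the adjoint group of $G$ is motivic, and $G$ is motivic if and only if $m\equiv\pm1\bmod8$.
\end{cor}

We recall why the conditions on the signature are necessary. Suppose that $G_M^\circ$ is $\SO(q)$ or $\Spin(q)$, with $\dim q\ge5$. Then $M$ has weight zero, so its Hodge structure is a homomorphism $h$ from the circle to $G_M^\circ(\R)$. Since $M$ has a motivic polarization, $\Ad h(-1)$ is a Cartan involution. Hence the $(-1)$-eigenspace of $h(-1)$ in the standard representation has dimension $m_+$ or $m_-$. This dimension is $2a$, where $a$ is the number of positive odd weights of $h$ in that representation, counted with multiplicity. Finally, a circle in $\SO(q)$ lifts to $\Spin(q)$ exactly when the sum of its positive weights is even, that is, when $a$ is even.

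\textbf{Methods and organization of this paper.}
In \S\ref{sec:construction} we construct local systems with monodromy group $\SO(q)$ from quadratic twists of an elliptic surface. Such families were studied by Katz \cite{Ka02}, and Zywina applied them to the inverse Galois problem \cite{Zy}. Our main observation is that the signature and the local invariants of the intersection form can be adjusted independently. The signature depends on the number of singular fibers of each type and on the ramification of the period map. The local invariants can be changed through the widths of the multiplicative fibers, which we prescribe by means of a planar graph. We reach all signatures by using both the first and the third symmetric power of the elliptic fibration.

In \S\ref{sec:lifting} and \S\ref{sec:obstruction} we develop the tools for passing from $\SO(q)$ to $\Spin(q)$. The Kuga--Satake construction does not apply to our Hodge numbers, and we use the unramified geometric Langlands correspondence in its place. The idea of proving geometric origin by splitting a Hecke eigensheaf off a delta sheaf is due to F{\ae}rgeman \cite{Fa}, who treats rigid local systems. Ours need not be rigid, and we isolate them with an averaging functor of the kind used in \cite{FGV}. An induction in the style of algebraic cobordism then disposes of the remaining obstruction. Theorem \ref{main} is proved in \S\ref{sec:motives}. In \S\ref{sec:NL} we prove Theorem \ref{all forms}, using a theorem of Khelifa and Urbanik \cite{KU} on Hodge loci. In \S\ref{sec:comparison} we compare our results with \cite{Ta} and \cite{KS}, and say what remains open.

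\subsection{Notation}\label{sec:notation}
Quadratic forms are nondegenerate. We write $W(\Q)$ for the Witt ring, $\qf{x}$ for the class of a form of rank one, and $\partial_p\colon W(\Q)\to W(\mathbb F_p)$ for the second residue. A class is \emph{unramified} at $p$ if $\partial_p$ kills it. The classes unramified at all primes are the multiples of $\qf1$ \cite[Chapter IV]{MH}.

All base fields of motives are countable subfields of $\CC$. For such a field $F$, let $\NM(F)$ be the Tannakian category of Nori motives with rational coefficients, and let $\cG_F$ be its Galois group for the Betti realization. Every object has a weight filtration. The pure objects are semisimple and polarizable, and they are Andr\'e's motives. The group $\cG_{\overline F}$ is the kernel of $\cG_F\to\mathrm{Gal}(\overline F/F)$, so $\cG_F^\circ$ does not change under algebraic extensions. The $l$-adic realization gives a homomorphism $\mathrm{Gal}(\overline F/F)\to\cG_F(\Q_l)$. For all this see \cite[Chapters 9 and 10]{HMS}. For a variety $Y$ we put $[Y]=\sum(-1)^i[H^i_c(Y)]\in K_0(\NM(F))$. This class is additive in stratifications. We put $\mathbb L=[\mathbb A^1]$.

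Nori motives extend to a theory of motivic sheaves with the six operations (\cite{IM}, \cite{Te}). We need two further facts. Let $K$ be algebraically closed, let $X$ be a smooth projective connected curve over $K$, and let $F=K(X)$.
\begin{itemize}
\item[(M1)] The map $\cG_F\to\cG_K$ is surjective. Its kernel is the Tannaka group of those local systems on dense Zariski open subsets of $X(\CC)$ which are subquotients of local systems underlying motives over $F$. See \cite{Ay14}, \cite{CG} and \cite[\S 8]{Ja}.
\item[(M2)] For $x\in X(K)$, nearby cycles give an exact tensor functor $\psi_x\colon\NM(F)\to\NM(K)$ which is the identity on constant motives. Suppose that $Y$ is smooth and projective over $F$, with a regular projective model near $x$ whose fiber is a reduced simple normal crossings divisor $\bigcup D_i$. Then
\[
\psi_x[Y]=\sum_{I\ne\emptyset}(1-\mathbb L)^{|I|-1}[D_I^\circ],\qquad D_I^\circ=\bigcap_{i\in I}D_i\setminus\bigcup_{i\notin I}D_i .
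\]
See \cite[Chapter 3]{Ay07}, \cite{Ay14} and \cite{AIS}, together with \cite{CG} and \cite{IM} for the passage to Nori motives.
\end{itemize}

\section{Construction of orthogonal local systems}\label{sec:construction}

Let $f\colon\cE\to\PP^1$ be a minimal complex elliptic surface with a section and nonconstant $j$-invariant. We call $\cE$ \emph{admissible} if the following hold.
\begin{itemize}
\item The singular fibers are $s$ fibers of types $\mathrm I_{n_1},\dots,\mathrm I_{n_s}$, $r$ fibers of type $\mathrm I_0^*$, and $\epsilon$ fibers of type $\mathrm{III}$.
\item The local period map to the upper half plane is unramified at the fibers of type $\mathrm I_0^*$, and $j-1728$ has a simple zero at the fibers of type $\mathrm{III}$.
\end{itemize}
The $n_i$ are the \emph{widths} of $\cE$. Note that $s\ge1$. Let $e$ be the number of zeros of the derivative of the period map at smooth fibers, counted with multiplicity.

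Let $k\in\{1,3\}$. Let $\iota\colon U\to\PP^1$ be the locus of smooth fibers, put $W=\Sym^kR^1f_*\Q|_U$, and define
\[
V=V_k(\cE)=H^1(\PP^1,\iota_*W)=\mathrm{im}\bigl(H^1_c(U,W)\to H^1(U,W)\bigr).
\]
This is a Hodge structure of even weight $k+1$, polarized up to sign by the cup product \cite{Zu}. We normalize the sign, depending only on $k$, so that the form is positive on the real points of $\bigoplus_{(p-p')/2\text{ odd}}V^{p,p'}$ and negative on their orthogonal complement. If the signature is $(2a,b)$, then $a=h^{2,0}$ for $k=1$ and $a=h^{3,1}$ for $k=3$.

\begin{lem}\label{hodge}
We have $\dim V=ks+(k+1)(r+\epsilon-2)$. If $k=1$, then $h^{1,1}=e+r+\epsilon$. If $k=3$, then $h^{3,1}=e+r$ and $h^{2,2}=e+r+\epsilon$.
\end{lem}
\begin{proof}
The local system $W$ is irreducible. Its local invariants have dimension $1$ at a multiplicative fiber and $0$ at an additive fiber. So the first formula is the Euler--Poincar\'e formula.

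Choose a Galois cover $X\to\PP^1$ over which $\cE$ becomes semistable, and let $\omega$ be the Hodge bundle on $X$. Let $R$ be the divisor of the Kodaira--Spencer map $\omega\to\omega^{-1}\otimes\Omega^1_X(\log)$, where the poles are at the multiplicative fibers. The divisor $R$ avoids these fibers, and it is the ramification divisor of the period map. By \cite[\S 12]{Zu}, for $1\le p\le k$ and $i=2p-k$, the $(p,k+1-p)$-part of the parabolic cohomology of $W$ on $X$ is the hypercohomology of $\omega^i\to\omega^{i-2}\otimes\Omega^1_X(\log)$. It therefore equals $H^0(R,\omega^{i-2}\otimes\Omega^1_X)$, and $V^{p,k+1-p}$ is the subspace of Galois invariants.

We count the invariants above a point $x\in\PP^1$ of potentially good reduction. Let $z$ be a coordinate at $x$, and let $w=z^{1/N}$ be a coordinate on $X$ above $x$. A generator of $\omega$ is $\eta=z^\lambda\eta_0$, where $\eta_0$ is a N\'eron differential at $x$, and $12\lambda$ is the Euler number of the fiber. Let $N\theta$ be the ramification index of the period map on $X$. The stalk of $\omega^{i-2}\otimes\Omega^1_X|_R$ has the basis $w^n\eta^{i-2}\,dw/w$, for $0<n<N\theta$. Such a vector is invariant under inertia exactly when $n/N+(i-2)\lambda\in\Z$. So the contribution of $x$ is the number of integers in the open interval
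\[
\bigl((i-2)\lambda,\ (i-2)\lambda+\theta\bigr).
\]
At a smooth fiber $\lambda=0$, and this number is $\theta-1$. At a fiber of type $\mathrm I_0^*$ we have $(\lambda,\theta)=(\frac12,1)$, and the number is $1$ because $i$ is odd. At a fiber of type $\mathrm{III}$ we have $(\lambda,\theta)=(\frac14,\frac12)$, and the number is $0,1,0$ for $i=3,1,-1$ respectively.
\end{proof}

\begin{lem}\label{witt}
There are $c\in\Q^\times$ and a finitely generated subgroup $A\subset W(\Q)$, depending only on $k$, such that for every admissible $\cE$ the Witt class of $V_k(\cE)$ is
\[
\qf c\sum_{i=1}^s\qf{n_i}+\kappa,
\]
where $\kappa\in A$ depends only on $k$, $\sum n_i$, $r$ and $\epsilon$.
\end{lem}
\begin{proof}
We use Meyer's cocycle \cite{Me}, with values in the Witt group. Let $\SL_2(\Z)$ act on the symplectic space $(\Sym^k\Q^2,\Omega)$. For $g,h\in\SL_2(\Z)$, consider the local system on a pair of pants with boundary monodromies $g$, $h$ and $(gh)^{-1}$. Let $\tau(g,h)\in W(\Q)$ be the class of the cup product on the image of $H^1_c\to H^1$. The usual proof of Novikov additivity works in the Witt group. It shows that $\tau$ is a $2$-cocycle, and that the class of $V$ is
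\begin{equation}\label{eq:novikov}
\sum_{i=1}^{n-1}\tau(g_1\cdots g_i,\,g_{i+1}),
\end{equation}
where $g_1,\dots,g_n$ are the local monodromies, with product $1$. A half twist of the pair of pants gives $\tau(g,h)=\tau(h,g)$. Up to a universal sign, $\tau(g,h)$ is the class of the nondegenerate quotient of Meyer's form
\[
\Omega\bigl(x+y,(1-h)y'\bigr)\quad\text{on}\quad\{(x,y):(g^{-1}-1)x+(h-1)y=0\}.
\]

Let $T$ be the monodromy of a fiber of type $\mathrm I_1$. It acts as $\exp N$, where $N$ is regular nilpotent. Take $g=T^\alpha$ and $h=T^\gamma$ with $\alpha,\gamma>0$. The solutions of the linear equation are $x\in u(N)y+\ker N$, where $u(N)$ is the power series $(\exp(\gamma N)-1)/(1-\exp(-\alpha N))$. The summand $\ker N$ lies in the radical. What remains is the form $\Omega(y,F(N)y')$, where
\[
F(N)=(1+u(-N))(1-\exp(\gamma N))=-\frac{\gamma(\alpha+\gamma)}{\alpha}N+\cdots.
\]
In a basis $v,Nv,\dots,N^kv$, its $(i,j)$ entry vanishes for $i+j\ge k$ and is nonzero for $i+j=k-1$. So its Witt class is that of the entry with $i=j=(k-1)/2$. Thus, for some $c$ depending only on $k$,
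\begin{equation}\label{eq:pants}
\tau(T^\alpha,T^\gamma)=\qf{c\,\alpha\gamma(\alpha+\gamma)}=\qf c\bigl(\qf\alpha+\qf\gamma-\qf{\alpha+\gamma}\bigr).
\end{equation}

The braid group $B_3$ is a central extension of $\SL_2(\Z)$ by an infinite cyclic group with generator $\zeta$, which injects into $H_1(B_3,\Z)=\Z$. Since $H_2(B_3,\Z)=0$, we have $H^2(B_3,W(\Q))=0$. So there is a function $\Phi$ on $B_3$ with $\tau(g,h)=\Phi(g)+\Phi(h)-\Phi(gh)$. The symmetry of $\tau$ makes $\Phi$ a class function. Fix lifts $t,t',t''\in B_3$ of the monodromies of types $\mathrm I_1$, $\mathrm I_0^*$ and $\mathrm{III}$. Lift each $g_i$ to a conjugate of a power of $t$, or of $t'$, or of $t''$, according to its type. The product of the lifts is $\zeta^d$. Its image in $H_1(B_3,\Z)$ shows that $d$ depends only on $\sum n_i$, $r$ and $\epsilon$. The sum \eqref{eq:novikov} telescopes to
\[
\sum_i\Phi(t^{n_i})+r\Phi(t')+\epsilon\Phi(t'')-d\,\Phi(\zeta).
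\]
By \eqref{eq:pants}, $\Phi(t^n)=\qf{cn}+n(\Phi(t)-\qf c)$ for $n\ge1$. So we may take for $A$ the group generated by $\Phi(t)-\qf c$, $\Phi(t')$, $\Phi(t'')$ and $\Phi(\zeta)$.
\end{proof}

Suppose that $r\ge1$, and choose a coordinate $z$ on $\PP^1$ so that the fiber at $\infty$ has type $\mathrm I_0^*$. For $t\in U$, let $\cE_t$ be the quadratic twist of $\cE$ by $z-t$. The twist moves this fiber from $\infty$ to $t$. For general $t$, the surface $\cE_t$ is admissible with the same invariants as $\cE$. The spaces $V_k(\cE_t)$ form an orthogonal local system $\mathbb V$ on $U$. By Lemmas \ref{hodge} and \ref{witt}, its fibers are isometric to $V$.

\begin{lem}\label{monodromy}
Assume that $r\ge1$, that $V$ is indefinite of dimension at least $5$, and that $\epsilon=0$ if $k=1$. Then the connected algebraic monodromy group of $\mathbb V$ is $\SO(V)$.
\end{lem}
\begin{proof}
As $k$ is odd, $\mathbb V$ is the middle convolution of $W$ with the quadratic character. By \cite[2.8.5, 3.3.3 and 3.3.6]{Ka96} it is absolutely irreducible. Moreover, at each finite puncture the quotient of $\mathbb V$ by its local invariants is the corresponding quotient of $W$, twisted by $-1$. Write $J_3$ for a unipotent Jordan block of size $3$. The monodromy group $\Gamma$ is then generated by elements of the following kinds:
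\begin{itemize}
\item for a fiber $\mathrm I_n$, a reflection if $k=1$, and $(-J_3)\oplus1$ if $k=3$;
\item for a fiber $\mathrm I_0^*$, a unipotent element;
\item for a fiber $\mathrm{III}$, the element $\mathrm{diag}(i,i,-i,-i,1,\dots,1)$, where $i^2=-1$.
\end{itemize}
The group $\Gamma$ is infinite, because it is absolutely irreducible and preserves an indefinite form. So the identity component $H$ of its Zariski closure is nontrivial. It is semisimple by Deligne's theorem, and it contains every unipotent element of $\Gamma$. Let $V_1,\dots,V_n$ be the $H$-isotypic components of $V_\CC$. They are permuted transitively by $\Gamma$, and the irreducible $H$-submodules of $V_\CC$ have dimension at least $2$. We claim that $H$ acts irreducibly.

Let $k=1$. If $g$ moves $V_j$, then $g-1$ is injective on $V_j$. So no generator moves a component, and $n=1$. Hence $V_\CC=V'\otimes V''$, where $H$ acts irreducibly on $V'$ and trivially on $V''$, and each $g\in\Gamma$ has the form $g'\otimes g''$. If $g''$ is not scalar, then $g-1$ is injective on $V'\otimes v$ for any $v$ that is not an eigenvector of $g''$. So $g''$ is scalar for every generator, and $\dim V''=1$.

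Let $k=3$. Then $H$ contains an element conjugate to $J_3\oplus1$. Hence one of the $V_j$ is irreducible under $H$ and has dimension at least $3$, and the same then holds for all of them. Suppose that a generator $g$ permutes $\ell\ge2$ components cyclically. On their sum, $g$ is conjugate to its multiple by any $\ell$-th root of unity. The sum has dimension at least $6$, so $1$ is an eigenvalue on it, and hence so is every $\ell$-th root of unity. This leaves only $g=(-J_3)\oplus1$ and $\ell=2$. But then a Jordan block of size $3$ would also occur for the eigenvalue $1$, which is false. So $n=1$, and the claim follows.

If $k=1$, the Lie algebra of $H$ is normalized by a reflection. If $k=3$, it contains $\mathrm{diag}(1,0,\dots,0,-1)$ by the Jacobson--Morozov theorem. An irreducible semisimple Lie algebra with either property is $\mathfrak{sl}$, $\mathfrak{so}$ or $\mathfrak{sp}$ in its standard representation \cite[Theorems 1.2 and 1.4]{Ka90}. Since $H\subset\SO(V)$, equality holds.
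\end{proof}

\begin{prop}\label{existence}
There is an absolute constant $C$ with the following property. Let $P\ge2$, and let $q$ be unramified at all primes greater than $P$, of signature $(2a,b)$ with $a,b\ge1$ and $2a+b\ge CP^3$. Then there are $k\in\{1,3\}$ and an admissible surface $\cE$ over $\bQ$, satisfying the hypotheses of Lemma \ref{monodromy}, such that $V_k(\cE)$ is isometric to $q$.
\end{prop}
\begin{proof}
Choose $P_0\ge11$ so that, for both values of $k$, the class $\qf c$ and the group $A$ of Lemma \ref{witt} are unramified at all primes greater than $P_0$. Put $C=340P_0^3$. Replace $P$ by $\max(P,P_0)$, rounded down to an integer, and put $D_0=20P^3$. Then $2a+b\ge17D_0$.

\emph{Numerical data.} We choose $k$, $e$, $r$, $\epsilon$ and a further integer $u$ as follows.
\begin{enumerate}
\item If $2a-b\ge D_0$, take $k=1$, $\epsilon=e=0$, $r=b$ and $u=2a-b+2$.
\item If $-2D_0<2a-b<D_0$, take $k=1$, $\epsilon=0$, $e=8D_0-1$, $r=b-e$ and $u=2a-b+2+e$. Note that $b>8D_0$ in this case.
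\item If $b-2a\ge2D_0$, take $k=3$, $e=0$ and $r=a$. Let $\epsilon\in\{0,\dots,5\}$ be congruent to $a+b+2$ modulo $6$, and put $u=(b-2a+2-4\epsilon)/3$. The numerator is congruent to $3(a-\epsilon)$ modulo $6$.
\end{enumerate}
Put $D=2u+\epsilon$. In each case
\[
r\ge1,\qquad u+\epsilon+r\equiv0\bmod2,\qquad D\ge D_0+e.
\]
By Lemma \ref{hodge}, for an admissible surface with these invariants and $s=u+e+2$, the space $V_k$ has signature $(2a,b)$.

\emph{A planar graph.} Let $N$ be a power of $2$ with $2P+7\le N\le4P+14$. Put $d_1=4$ if $e=0$, and $d_1=e+1$ otherwise. Let $d_N\in\{4+\epsilon,6+\epsilon\}$ be congruent to $D$ modulo $4$. Let $x_2,\dots,x_{N-1}$ be positive integers, to be chosen below, with
\begin{equation}\label{eq:sum}
x_2+\dots+x_{N-1}=(D-d_1-d_N)/4 .
\end{equation}
Put $d_i=4x_i$ for $1<i<N$.

Draw an $N$-gon on the sphere. At each vertex attach one or more nested loops, lying outside the polygon. At the last vertex also attach $\epsilon$ half-edges, inside the innermost loop. Choose the numbers of loops so that the $i$-th vertex has degree $d_i$. The graph has $u$ edges and $\epsilon$ half-edges. It has one face of each of the degrees $N$, $2N$ and $1+\epsilon$, a further $N-1$ faces of degree $1$, and $u-2N$ faces of degree $2$. In particular, the face degrees do not depend on the $x_i$.

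The rotation about the vertices, the reversal of the edges and the rotation about the faces are permutations of the $D$ edge ends at the vertices. They have product $1$ and generate a transitive group. The second has $u$ transpositions and $\epsilon$ fixed points. If $e>0$, remove the cycle of the first vertex from the first permutation, and write it as a product of $e$ transpositions. This does not change the total ramification, so the associated cover of the sphere still has genus zero.

\emph{The surface.} The elliptic surface $y^2=x^3+x^2+wx$ over the $w$-line has singular fibers $\mathrm I_1$, $\mathrm{III}^*$ and $\mathrm I_2$, at $w=\frac14$, $\infty$ and $0$. The $w$-line is $X_0(2)$. So the period map is unramified at the smooth fibers, and $j-1728$ has a simple zero at $\infty$. By the Riemann existence theorem, our permutations are the monodromy of a map $\PP^1\to\PP^1$ over $\bQ$ of degree $D$. We place the three main branch points at $\frac14$, $\infty$ and $0$, in that order, and the $e$ simple ones elsewhere.

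The pullback of the surface has $u$ fibers of type $\mathrm I_0^*$ and $\epsilon$ fibers of type $\mathrm{III}^*$ above $\infty$. Take the quadratic twist ramified at these points and at $r$ further general algebraic points. This is possible because $u+\epsilon+r$ is even. The result $\cE$ is admissible with invariants $e$, $r$ and $\epsilon$, and the Riemann--Hurwitz formula gives $s=u+e+2$. Its widths are the $d_i$ and twice the face degrees, except that $d_1$ is replaced by $d_1$ widths equal to $1$ if $e>0$. Their sum is $3D$.

\emph{The Witt class.} By Lemma \ref{witt}, the class of $V_k(\cE)$ is $\qf c\sum\qf{x_i}+\kappa'$, where $\kappa'$ does not depend on the $x_i$ and is unramified at all primes greater than $P$. Put $\xi=\qf c(q-\kappa')$. We choose the $x_i$ so that $\sum\qf{x_i}$ and $\xi$ have the same residues.

Go through the primes $p\le P$ in decreasing order. Every element of $W(\mathbb F_p)$ has a representative of dimension at most $2$. So we can correct the residue at $p$ with at most two terms $\qf{pv}$, where $0<v<p$. These terms do not affect the residues at larger primes. In all we use at most $2P$ integers, each less than $P^2$. Set all but five of the remaining $x_i$ equal to $1$. The right side of \eqref{eq:sum} is at least $(20P^3-15)/4$, so the amount left for the last five is at least $34$. Every integer $\ge34$ is a sum of five positive squares, and we take these as the last five $x_i$.

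Now $\sum\qf{x_i}-\xi$ is a multiple of $\qf1$, so $V_k(\cE)-q$ is a multiple of $\qf c$ in $W(\Q)$. Its signature is zero, so it vanishes. Since the dimensions agree, $V_k(\cE)$ is isometric to $q$.
\end{proof}

\section{Lifting local systems of geometric origin}\label{sec:lifting}

In this section we work over $\CC$. We identify regular holonomic $D$-modules with constructible sheaves. A bounded constructible complex is \emph{of geometric origin} if the simple constituents of its perverse cohomology are of geometric origin in the sense of \cite[6.2.4]{BBD}. On a stack we require this after pullback to every variety. The property is preserved by direct summands, tensor products, pullbacks, and pushforwards along representable maps of finite type. An irreducible local system has it if and only if, on a dense open set, it is a summand of $R^ig_*\CC$ for a smooth projective morphism $g$ \cite[\S 5]{Fa}.

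Let $X$ be a smooth projective connected curve. Let $H$ be a simply connected almost simple group, with Lie algebra $\mathfrak h$. Let $\Bun$ be the stack of bundles on $X$ for the Langlands dual group of $H$, and let $\LS$ be the derived stack of de Rham $H$-local systems. We use two statements from the geometric Langlands correspondence \cite{GR}.
\begin{itemize}
\item[(L1)] There is an action $\star$ of $\mathrm{QCoh}(\LS)$ on the category $D(\Bun)$ of $D$-modules. For a representation $\rho$ of $H$, the Hecke functor $T_\rho\colon D(\Bun)\to D(\Bun\times X)$ is the action of the universal local system attached to $\rho$. (This is due to Drinfeld and Gaitsgory.)
\item[(L2)] For every irreducible $\sigma\in\LS(\CC)$ there is a nonzero holonomic Hecke eigensheaf $\mathcal A_\sigma$ \cite[I, Theorem 6.1.3]{GR}. It satisfies $Q\star\mathcal A_\sigma\cong\sigma^*Q\otimes\mathcal A_\sigma$ for all $Q\in\mathrm{QCoh}(\LS)$.
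\end{itemize}

\begin{prop}\label{lifting}
Let $\sigma\colon\pi_1(X)\to H(\CC)$ have Zariski-dense image. If $\Ad\sigma$ is of geometric origin, then so is $\rho\circ\sigma$ for every representation $\rho$ of $H$.
\end{prop}
\begin{proof}
We may assume that $\rho$ is irreducible, so that $\rho\circ\sigma$ is irreducible. Let $Q$ be the perfect complex on $\LS$ whose fiber at $\sigma'$ is $R\Gamma(X,\Ad\sigma\otimes\Ad\sigma')$. The local system $\Ad\sigma$ is irreducible and self-dual. So if $\Ad\sigma'\not\cong\Ad\sigma$, this fiber is concentrated in degree $1$, where it has dimension $-\chi(X)(\dim H)^2$. Fix an integer $d$ larger than this number, and put $S=\Sym^dQ$. The fiber of $S$ at such a point $\sigma'$ is a $d$-th exterior power, so it vanishes. The fiber of $S$ at $\sigma$ is nonzero, because $H^0(X,\Ad\sigma\otimes\Ad\sigma)\ne0$.

If $\Ad\sigma'\cong\Ad\sigma$, then $\sigma'$ has Zariski-dense image. It differs from $\sigma$ by an automorphism of $H$ and a homomorphism from $\pi_1(X)$ to the center. So the support of the perfect complex $S$, which is closed, consists of finitely many points with finite automorphism groups. Hence $S$ has a direct summand $S_\sigma\ne0$ supported at $\sigma$ alone. The stack $\LS$ is smooth at $\sigma$. Therefore $S_\sigma$ lies in the thick subcategory generated by the skyscraper $\cO_\sigma=\sigma_*\CC$.

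Choose $y\in\Bun(\CC)$ with $y^!\mathcal A_\sigma\ne0$. Put $\delta_y=y_!\CC$ and $\mathcal B=S_\sigma\star\delta_y$. Then
\[
R\mathrm{Hom}(\mathcal B,\mathcal A_\sigma)=R\mathrm{Hom}(\delta_y,S_\sigma^\vee\star\mathcal A_\sigma)=\sigma^*S_\sigma^\vee\otimes y^!\mathcal A_\sigma\ne0,
\]
so $\mathcal B\ne0$. By (L1), the functor $Q\star(-)$ is given, up to a shift, by applying $T_{\mathfrak h}$, tensoring with $\Ad\sigma$ and pushing forward along $X$. So it preserves complexes of geometric origin. Since $\mathcal B$ is a summand of $Q^{\otimes d}\star\delta_y$, both $\mathcal B$ and $T_\rho\mathcal B$ are of geometric origin.

The complex $T_\rho\mathcal B$ is nonzero. Indeed, applying the Hecke functors of $\rho$ and $\rho^\vee$ at one point of $X$ gives an object with $\mathcal B$ as a summand. So for some $y'\in\Bun(\CC)$, the $!$-restriction $\mathcal C$ of $T_\rho\mathcal B$ to $y'\times X$ is nonzero and of geometric origin. On the other hand, (L1) and the projection formula give
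\[
T_\rho(\cO_\sigma\star\delta_y)\cong(\cO_\sigma\star\delta_y)\boxtimes(\rho\circ\sigma).
\]
Hence $\mathcal C$ lies in the thick subcategory generated by the tensor product of $\rho\circ\sigma$ with a complex of vector spaces. Every simple constituent of the cohomology of $\mathcal C$ is therefore isomorphic to $\rho\circ\sigma$.
\end{proof}

\section{The obstruction to lifting to spin groups}\label{sec:obstruction}

In this section all motivic Galois groups are extended to $\CC$. Let $\Cov(F)$ be the group of central extensions of $\cG_F^\circ$ by $\mu_2$. It is killed by $2$. Let $\delta\in\Cov(F)$ be the cover obtained by taking a square root of the Tate character.

An orthogonal representation of $\cG_F^\circ$ has a \emph{spin class} in $\Cov(F)$, the pullback of $\Spin\to\SO$. This class is additive in orthogonal sums. It does not depend on the invariant form: two such forms differ by a self-adjoint automorphism, and this has a self-adjoint square root commuting with the group. If $M$ is pure of weight $2j$, then $M(j)$ is orthogonal, and we let $\beta(M)$ be its spin class modulo $\delta$. If $M$ is pure of odd weight, we put $\beta(M)=0$. This defines a homomorphism
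\[
\beta\colon K_0(\NM(F))\to\Cov(F)/\langle\delta\rangle,
\]
compatible with extension of $F$. It is invariant under Tate twists and duality, and it kills motives of rank one. We write $\beta(Y)$ for $\beta([Y])$. If $Y$ is smooth and projective of dimension $n$, then $\beta(Y)=\beta(H^n(Y))$ by Poincar\'e duality.

In the setting of (M2), the functor $\psi_x$ gives a section $s_x\colon\cG_K\to\cG_F$.

\begin{lem}\label{nearby}
For every $M\in\NM(F)$ we have $\beta(\psi_xM)=s_x^*\beta(M)$.
\end{lem}
\begin{proof}
We may assume that $M$ is pure of weight $w\in\{0,1\}$. Let $M_i$ be the graded piece of weight $i$ of $\psi_xM$. A polarization of $M$ makes $M_i$ and $M_{2w-i}$ dual up to a twist. So $\beta(\psi_xM)=\beta(M_w)$, which settles the case $w=1$.

Let $w=0$. Then $s_x^*\beta(M)$ is the spin class of $\psi_xM$. A double cover of a connected group is determined by its restriction to a Levi subgroup. Under a Levi subgroup, $\psi_xM$ is the orthogonal sum of $M_0$ and the hyperbolic spaces $M_i\oplus M_i^\vee$ for $i>0$. The spin class of $M_i\oplus M_i^\vee$ is the square root cover of $\det M_i$. Since $M_i$ is polarizable, $\det M_i$ is a power of the Tate character on $\cG_K^\circ$. So this class lies in $\langle\delta\rangle$.
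\end{proof}

\begin{lem}\label{invariance}
Let $K$ be algebraically closed, and let $U$ be a smooth connected curve over $K$. Let $f\colon Y\to U$ be smooth and projective of even relative dimension $n$. If the local monodromies of $R^nf_*\Q$ at infinity are finite, then $\beta(Y_x)$ is independent of $x\in U(K)$.
\end{lem}
\begin{proof}
We may replace $U$ by a finite cover. So assume that $R^nf_*\Q$ extends to a local system on the smooth completion $X$, and that its algebraic monodromy group $H$ is connected. It is semisimple; let $\prod H_i$ be its simply connected cover, with each $H_i$ almost simple. The obstruction to lifting the monodromy representation to $\prod H_i$ lies in $H^2$ of $X$ with finite coefficients. It dies on a cover of sufficiently divisible degree. So we may assume that there is a lift $(\sigma_i)$. Each $\sigma_i$ has Zariski-dense image.

Each $\Ad\sigma_i$ is a summand of the tensor square of $R^nf_*\CC$. By Proposition \ref{lifting}, every irreducible local system attached to $\sigma_i$ is generically a summand of the cohomology of a smooth projective family over $\CC$. After spreading out and specializing, we may take this family to be defined over $K$.

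Let $F=K(X)$, and let $\cK$ be the kernel of $\cG_F\to\cG_K$. By (M1), the homomorphism $\cK\to H$ now lifts to $\prod H_i$. So the spin cover of $\cG_F^\circ$ attached to $H^n(Y_F)(n/2)$ splits over $\cK^\circ$. The splitting is unique, so its image is normal, and the cover descends to $\cG_F^\circ/\cK^\circ$. The kernel of $\cG_F^\circ/\cK^\circ\to\cG_K^\circ$ is profinite, hence central. Therefore any two sections of this map coincide. It follows that $s_x^*\beta(Y_F)$ is independent of $x$. By Lemma \ref{nearby} and (M2), it equals $\beta(Y_x)$.
\end{proof}

\begin{prop}\label{vanishing}
For every variety $Y$ over $\bQ$ we have $\beta(Y)=0$.
\end{prop}
\begin{proof}
We use induction on $n=\dim Y$, the case $n=0$ being clear. By the induction hypothesis, $\beta$ is a birational invariant in dimension $n$. So we may take $Y$ smooth, projective and connected. We may also assume that $n$ is even, since otherwise $\beta(H^n(Y))=0$.

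Let $Z$ be a smooth projective connected variety of dimension $n+1$ over $\bQ$, and let $L$ be very ample on $Z$. Over any algebraically closed field $K\supset\bQ$, two smooth members of $|L|$ can each be joined to a general third member by a Lefschetz pencil. Since $n$ is even, the local monodromies of such a pencil have order at most $2$. By Lemma \ref{invariance}, all smooth members of $|L|$ over $K$ have the same $\beta$. Let $\varphi(L)$ be the common value for $K=\bQ$.

We claim that if $\bigcup D_i\in|L|$ is a reduced simple normal crossings divisor, then
\begin{equation}\label{eq:snc}
\varphi(L)=\sum\beta(D_i).
\end{equation}
Take a general $D'\in|L|$, and consider the pencil spanned by $D'$ and $\bigcup D_i$. Blow up $D'\cap D_1$, then the intersection of the strict transforms of $D'$ and $D_2$, and so on. We obtain a smooth projective variety with a map to $\PP^1$. Its fiber at $0$ is a reduced simple normal crossings divisor whose components are birational to the $D_i$. Its generic fiber $D_\eta$ is a smooth member of $|L|$ over $F=\bQ(t)$. The previous paragraph, for $K=\overline F$, gives $\beta(D_\eta)=\beta(D'_F)$. By Lemma \ref{nearby}, $\beta(\psi_0[D_\eta])=\beta(D')=\varphi(L)$. In the formula of (M2), $\beta$ kills every multiple of $1-\mathbb L$. The remaining terms give \eqref{eq:snc}.

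Applying \eqref{eq:snc} to a union of two general divisors gives $\varphi(L\otimes L')=\varphi(L)+\varphi(L')$. So $\varphi$ extends to a homomorphism on $\Pic Z$. Let $D\subset Z$ be a smooth connected divisor. Choose $L$ so that $L$ and $L(D)$ are very ample, and apply \eqref{eq:snc} to the union of $D$ and a general member of $|L|$. This gives $\varphi(\cO(D))=\beta(D)$.

Now $Y$ is birational to a hypersurface in $\PP^{n+1}$. Let $Z\to\PP^{n+1}$ be an embedded resolution of this hypersurface by blow-ups in smooth centers, with simple normal crossings exceptional divisor. Then $\Pic Z$ is generated by the preimage of a general hyperplane and the exceptional components. Each of these is smooth and birational to a product $\PP^1\times Y'$, and $\beta(\PP^1\times Y')=2\beta(Y')=0$. So $\varphi=0$ on $\Pic Z$. Since $Y$ is birational to a smooth divisor in $Z$, we get $\beta(Y)=0$.
\end{proof}

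If $\cE$ is an admissible surface over $\bQ$, then $V_k(\cE)$ is a pure motive, and its cup product is motivic.

\begin{cor}\label{vanishing for V}
For an admissible surface $\cE$ over $\bQ$ we have $\beta(V_k(\cE))=0$.
\end{cor}
\begin{proof}
Put $W_1=R^1f_*\Q|_U$. In the Grothendieck ring of motivic sheaves on $U$ we have $[W_1]=1+\mathbb L-[Rf_*\Q]$ and $[\Sym^3W_1]=[W_1]^3-2\mathbb L[W_1]$. Moreover $H^i_c(U,W)=0$ for $i\ne1$. So $[H^1_c(U,W)]$ is a $\Z[\mathbb L]$-linear combination of the classes of the fiber powers of $\cE|_U$. It is killed by $\beta$, by Proposition \ref{vanishing}. The kernel of $H^1_c(U,W)\to V_k(\cE)$ is the sum of the stalks of $\iota_*W$ at the multiplicative fibers, and these have rank one.
\end{proof}

\section{Motives with orthogonal and spin Galois groups}\label{sec:motives}

\begin{prop}\label{specialization}
Let $\cE_t$ be a family of admissible surfaces with constant invariants, parametrized by a smooth connected curve $B$ over $\bQ$. Suppose that the local system of the $V_k(\cE_t)$ is an orthogonal sum $\mathbb V'\oplus\mathbb V''$ such that:
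\begin{itemize}
\item the fibers of $\mathbb V'$ are isometric to a form $q$ of signature $(2a,b)$ and dimension at least $5$;
\item the connected algebraic monodromy group of $\mathbb V'$ is $\SO(q)$;
\item either $\mathbb V''=0$, or $k=1$ and $\mathbb V''$ has Hodge type $(1,1)$.
\end{itemize}
Then $\SO(q)$ is strongly motivic. If $a$ is even, so is $\Spin(q)$.
\end{prop}
\begin{proof}
By the Lefschetz $(1,1)$-theorem, $\mathbb V''_t$ is spanned by divisor classes. So for $t\in B(\bQ)$, the twist $M_t=\mathbb V'_t(\frac{k+1}2)$ is a motive of weight zero, and $G_{M_t}\subset\mathrm O(q)$. Descend the family to a number field, and fix a finite set $\Lambda$ of primes. By Hilbert's irreducibility theorem for compact $l$-adic Lie groups \cite[\S 10.6]{Se97}, there is a closed point $t$ at which, for each $l\in\Lambda$, the Galois image equals the image of the arithmetic fundamental group of $B$. The Zariski closure of this image contains $\SO(q)_{\Q_l}$. We may assume that $\Lambda$ is nonempty, so $G_{M_t}^\circ=\SO(q)$. After a finite extension of the number field, the Galois images lie in $\SO(q)(\Q_l)$. This proves the first assertion.

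Suppose that $a$ is even. Write $\cG=\cG_{\bQ}$, and let $\rho\colon\cG^\circ\to\SO(q)$ be the surjection given by $M_t$. By Corollary \ref{vanishing for V}, the spin class of $\rho$ is $0$ or $\delta$. Pull back along the Hodge cocharacter $\mu\colon\mathbb G_m\to\cG^\circ_\CC$. The pullback of $\delta$ is nontrivial, because $\mu$ has weight $\pm1$ on $\Q(1)$. The sum of the positive weights of $\mu$ on $M_t$ is $a$ if $k=1$, and $a+2h^{4,0}$ if $k=3$. It is even, so the pullback of the spin class is trivial. Hence the spin class is $0$, and $\rho$ lifts over $\CC$ to a homomorphism
\[
\tilde\rho\colon\cG^\circ\to\Spin(q).
\]
It is surjective because $\Spin(q)$ is connected. It is the only lift because $\cG^\circ$ is connected, and so it is defined over $\Q$.

Conjugation by an element of $\cG$ changes $\rho$ by conjugation by an element of $\mathrm O(q)$, and this automorphism lifts to $\Spin(q)$. By uniqueness, $\ker\tilde\rho$ is normal in $\cG$. The quotient $\cG/\ker\tilde\rho$ has identity component $\Spin(q)$. Choose a finite-dimensional representation $M$ of it over $\Q$ which contains $M_t$ and is faithful on $\Spin(q)$. Then $M$ is a pure motive of weight zero, and $G_M^\circ=\Spin(q)$. The motive $M$ and the inclusion of $M_t$ descend to a number field. After enlarging that field, the Galois image for each $l\in\Lambda$ lies in $\Spin(q)(\Q_l)$. Its Zariski closure maps onto $\SO(q)_{\Q_l}$, so it is all of $\Spin(q)_{\Q_l}$.
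\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We showed in the introduction that the conditions are necessary. For the converse, note that $q$ and $-q$ have isomorphic groups. So we may assume that $q$ has signature $(2a,b)$ with $a,b\ge1$, and that $a$ is even in case (1). Take $\cE$ and $k$ from Proposition \ref{existence}. By Lemma \ref{monodromy}, the general twists $\cE_t$ satisfy the hypotheses of Proposition \ref{specialization}, with $\mathbb V''=0$.
\end{proof}

\section{Realization of arbitrary forms on Noether--Lefschetz loci}\label{sec:NL}

For Theorem \ref{all forms} we fix one family for each signature. We then obtain every form of that signature, up to a scalar, as the orthogonal complement of divisor classes.

\begin{lem}\label{ambient}
Let $a\ge2$ and $1\le b'\le10a+4$. There is a family of admissible surfaces with constant invariants over a smooth irreducible complex variety $B$ such that:
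\begin{enumerate}
\item the spaces $V_1$ have Hodge numbers $(a,b',a)$;
\item their connected algebraic monodromy group is the full special orthogonal group;
\item the image of their period map has dimension $b'$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $n=2a+1$ and $e=b'-1$. Compose the $j$-function of the Legendre family with $z\mapsto z^n$. The result has degree $6n$ and $n+2$ poles. It has ramification index $3$ at every point above $0$ and $2$ at every point above $1728$, and it has no other finite branch points. We have $e\le6n-(n+2)$. So we can write its monodromy at $\infty$ as a product of $e$ transpositions and a permutation with $n+2+e$ cycles. This gives maps $j\colon\PP^1\to\PP^1$ with $e$ additional simple branch points, which may be chosen freely.

An elliptic surface with such a $j$-function has a quadratic twist whose singular fibers are multiplicative, apart from at most one of type $\mathrm I_0^*$ at a point of our choice. The Euler number is divisible by $12$ and $6n$ is not, so this fiber is present. Let the branch points and this fiber vary. After a generically finite base change and shrinking, we obtain a family over a base $B$ of dimension $e+1=b'$, with $s=n+2+e$, $r=1$ and $\epsilon=0$. Lemma \ref{hodge} gives (1), and Lemma \ref{monodromy} gives (2).

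The orthogonal complement of $V_1$ in $H^2$ is spanned by the section and the components of the fibers, so $p_g=a$. The infinitesimal Torelli theorem holds for minimal elliptic surfaces over $\PP^1$ with a section, nonconstant $j$ and $p_g\ge2$. This is due to Kii; see \cite{Kl}. So our family is locally trivial along any smooth curve in $B$ on which the period map is constant. Since $p_g\ge2$, the surface determines its elliptic fibration. Hence it determines the branch points of $j$ and the value of $j$ at the additive fiber. Generically these are local coordinates on $B$, which proves (3).
\end{proof}

\begin{lem}\label{embedding}
Let $q$ and $Q$ be forms over $\Q$ of signatures $(2a,b)$ and $(2a,b+\nu)$. Suppose that $\nu=3$, or that $\nu=2$ and $b$ is odd. Then $\lambda q$ is a subform of $Q$ for some rational $\lambda>0$.
\end{lem}
\begin{proof}
We need the anisotropic part of $Q\perp-\lambda q$ to have dimension at most $\nu$. By the Hasse--Minkowski theorem this is a local condition, and it holds over $\R$. Over $\Q_p$ an anisotropic form has dimension at most $4$, and it has square discriminant if its dimension is $4$. So for $\nu=3$ we may take $\lambda=1$.

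Let $\nu=2$. Since $\dim q$ is odd, the signed discriminant of $Q\perp-\lambda q$ is $\lambda d$, for a fixed $d$. Let $\Sigma$ be a finite set of primes, containing $2$, outside which $q$ and $Q$ are unimodular. Let $\lambda$ be the product of those $p\in\Sigma$ at which $d$ has even valuation. For $p\in\Sigma$, the discriminant is not a square. For $p\notin\Sigma$, the form is unimodular. In both cases its anisotropic part has dimension at most $2$.
\end{proof}

We use the following case of \cite[Theorem 1.9(ii)]{KU}. Consider a polarizable integral variation of Hodge structure on a smooth irreducible quasi-projective variety $B$, with period map $\Phi$ and generic Hodge datum $(G,\mathcal D)$. Suppose that $G$ is $\Q$-simple and equal to the connected algebraic monodromy group. Let $(G',\mathcal D')$ be a strict Hodge subdatum with
\[
\dim\Phi(B)>\dim\mathcal D-\dim\mathcal D'.
\]
Then the locus where the Mumford--Tate group lies in a $G(\Q)^+$-conjugate of $G'$ has a \emph{typical} component $B'$. This means that
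\[
\dim\Phi(B')=\dim\Phi(B)-(\dim\mathcal D-\dim\mathcal D_{B'}),
\]
where $\mathcal D_{B'}$ is the generic Mumford--Tate domain of $B'$.

\begin{proof}[Proof of Theorem \ref{all forms}]
Put $\nu=3$ if $b\ge3a-2$, and $\nu=2$ otherwise. Then $b'=b+\nu$ satisfies $a\nu<b'\le10a+3$. Take the family of Lemma \ref{ambient}, and twist its variation of Hodge structure to weight zero. Its generic Mumford--Tate group is $G=\SO(V)$, where $V$ is a fiber. Scaling $q$ changes neither of its groups. So by Lemma \ref{embedding} we may write $V=V'\perp V''$, where $V'\cong q$ and $V''$ is negative definite of dimension $\nu$.

The group $G(\R)^+$ is transitive on negative definite subspaces of dimension $\nu$. So there are points of $\mathcal D$ at which $V''$ has type $(0,0)$. They form a submanifold of codimension $a\nu$, and we let $\mathcal D'$ be a component of it. The generic Mumford--Tate group on $\mathcal D'$ is a nontrivial connected normal subgroup of the almost simple group $G'=\SO(V')$, hence equal to it. Since $b'>a\nu$, there is a typical component $B'$ as above.

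After moving the decomposition of $V$ by an element of $G(\Q)$, we may assume that $B'$ is locally a component of the locus where $V''$ has type $(0,0)$, and that $\mathcal D_{B'}\subset\mathcal D'$. Then $\dim\Phi(B')\ge b'-a\nu>0$, and typicality forces $\dim\mathcal D_{B'}=\dim\mathcal D'$. So the Lie algebra of the generic Mumford--Tate group of $B'$ contains all Hodge components of $\mathfrak{so}(V')$ of type other than $(0,0)$. These generate a nonzero ideal, so the group is $\SO(V')$. The connected algebraic monodromy group of the smooth locus of $B'$ is normal in it \cite{An92}. It is nontrivial because $\Phi$ is not constant on $B'$. So it equals $\SO(V')$.

Choose a smooth curve in $B'$ with the same monodromy group. On it the local system splits as $\mathbb V'\oplus\mathbb V''$, where $\mathbb V''$ is the largest local subsystem with finite monodromy. Spread out the curve and the family of surfaces, and specialize to a general $\bQ$-point of the parameter space. This preserves the local system and its decomposition. It also preserves the Hodge numbers of $\mathbb V''$, which is a subvariation by the theorem of the fixed part. Proposition \ref{specialization} now applies.
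\end{proof}

\begin{proof}[Proof of Corollary \ref{split}]
Since $m$ is odd, $G=\Spin(q)$ for some form $q$, and its adjoint group is $\SO(q)$. Up to sign, $q$ has signature $(2a,2a\pm1)$, where $m=4a\pm1$ and $a\ge2$. Theorem \ref{all forms} applies to this signature. The group $G$ can be motivic only if $a$ is even, and $a$ is even exactly when $m\equiv\pm1\bmod8$.
\end{proof}

\section{Comparison with the work of Tang and of Kret and Shin}\label{sec:comparison}

The representations of \cite{Ta} are defined over $\Q$, have distinct Hodge--Tate weights, and are potentially automorphic. Tang also explains how to obtain such spin-valued representations from \cite{KS} when $m\equiv\pm1\bmod8$. In both constructions the coefficients lie in a Hecke field that is not controlled, so the group is determined only over $\bQ$. Our motives have rational coefficients and a prescribed $\Q$-group. On the other hand, we do not control the number field over which they are defined, and we make no claim about automorphy.

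For odd $m$, the congruence in \cite{Ta} is the same as the one in Corollary \ref{split}. There it comes from complex conjugation, and here from the Weil operator. In both places it says that a split Cartan involution lifts to an involution of $\Spin_m$. Theorem \ref{main} shows that other real forms give motivic spin groups in every large dimension.

We do not answer Serre's question for all forms of spin groups. Three cases remain.
\begin{itemize}
\item \emph{Definite forms.} An integral variation of Hodge structure with a definite form has finite monodromy, so our method does not apply.
\item \emph{Forms of type $D_n$ that do not come from quadratic forms over $\Q$.}
\item \emph{Indefinite forms ramified at a prime that is large compared with the dimension, when the signature lies outside the range of Theorem \ref{all forms}.} The argument of \S\ref{sec:NL} needs more than $2h^{2,0}$ moduli, while our families have at most $h^{1,1}$. For example, we do not know whether $\Spin(q)$ is motivic for every $q$ of signature $(4,1)$.
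\end{itemize}

\end{document}
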